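\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ad}{\mathrm{Ad}}

\begin{document}

\title{Optimal $L^p$-norms of Hecke newforms at almost all prime levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost all primes $q$, every holomorphic newform of level $q$, of fixed weight and any nebentypus, satisfies the conjectured $L^p$ bound for $2<p\le 3$. For $p<3$ only a power of $\log q$ is lost. At almost all prime levels we also obtain $\|f\|_4^4\ll q^{-13/15+\epsilon}$. The proofs combine a positivity argument with a large values estimate for Maass forms of varying level.
\end{abstract}

\maketitle

\section{Introduction}

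A newform of large level is expected to be spread evenly over its modular curve, and its $L^p$-norms measure how far this is true. Let $q$ be prime, fix $k\ge1$, and let $\B_k(q)$ be the set of holomorphic newforms of weight $k$, level $q$ and any nebentypus. Put
\[
\|f\|_p=\Big(\int_{\Gamma_0(q)\backslash\mathbb H}|y^{k/2}f(z)|^p\,\frac{dx\,dy}{y^2}\Big)^{1/p}
\]
and normalize $\|f\|_2=1$. The curve has area $\asymp q$, so $\|f\|_p\gg q^{1/p-1/2}$ for $p\ge2$. The conjecture is that
\begin{equation}\label{conj}
\|f\|_p\ll q^{1/p-1/2+\epsilon}.
\end{equation}

Most work on \eqref{conj} concerns trivial nebentypus and $p=\infty$ or $p=4$. Khayutin, Nelson and Steiner \cite{KNS} proved that $\|f\|_\infty\ll q^{-1/4+\epsilon}$. For Maass forms, Blomer \cite{Bl} proved the case $p=4$ on average over $f$, and Liu, Masri and Young \cite{LMY} showed that $\|f\|_4^4\ll q^{-1/2+\epsilon}$. For large $k$, Buttcane and Khan \cite{BK} obtained
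\begin{equation}\label{bk}
\|f\|_4^4\ll q^{-3/4-\delta+\epsilon},
\end{equation}
where $\delta$ is a subconvexity saving for $GL(2)$. The savings available from \cite{KY,BlK} are less than $1/20$. The $L^4$ problem has been solved for Maass forms of large eigenvalue by Ki \cite{Ki}, with an asymptotic formula by Zhu \cite{Zh}, and in the depth aspect by Fischer \cite{Fi}. Those proofs use oscillation of a Whittaker function, which is absent at prime level. There, interpolating the published bounds for individual forms misses \eqref{conj} by a power of $q$ for every $p>2$.

We prove \eqref{conj} in a fixed range of $p$, for all newforms at once, outside a sparse set of levels.

\begin{theorem}\label{main}
Let $2<p<3$ and $\epsilon>0$. There is $A=A(p,\epsilon)$ such that, for all but $O(Q^{p-2+\epsilon})$ primes $q\le Q$, every $f\in\B_k(q)$ satisfies
\[
\|f\|_p\ll q^{1/p-1/2}(\log q)^A.
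\]
\end{theorem}

Implied constants may depend on $k,p,\epsilon$ and other fixed parameters. At these levels, a subset occupying a proportion $s$ of the curve carries at most $O(s^{1-2/p}(\log q)^{2A})$ of the mass of any newform. We can also treat the endpoint and improve \eqref{bk}.

\begin{theorem}\label{four}
For each $\epsilon>0$ there is $c>0$ such that, for all but $O(Q^{1-c})$ primes $q\le Q$, every $f\in\B_k(q)$ satisfies
\[
\|f\|_3\ll q^{-1/6+\epsilon},\qquad \|f\|_4^4\ll q^{-13/15+\epsilon}.
\]
\end{theorem}

The first of these bounds is best possible up to the $\epsilon$. It has the following consequence, for which the convexity bound is $q^{5/4+\epsilon}$.

\begin{corollary}\label{triple}
Fix even weights $k_1,k_2$ and $k_3=k_1+k_2$. For each $\epsilon>0$ there is $c>0$ such that, for all but $O(Q^{1-c})$ primes $q\le Q$,
\[
L(\tfrac12,f_1\times f_2\times f_3)\ll q^{1+\epsilon}
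\]
for all $f_i\in\B_{k_i}(q)$ of trivial nebentypus.
\end{corollary}

These results fall short of the $L^4$ conjecture in two ways: the optimal range stops at $p=3$, and we cannot remove the exceptional levels. For a prescribed $q$ they do not improve \eqref{bk}.

We deduce both theorems from an estimate for Maass forms. A Maass newform $g$ always has weight zero and trivial nebentypus. We write $\lambda_g(n)$ for its Hecke eigenvalues and $\frac14+t_g^2$ for its Laplace eigenvalue.

\begin{theorem}\label{large}
Let $\epsilon>0$ and $j\in\mathbb N$. For all sufficiently small $\kappa>0$ the following holds. Let $\G$ be a set of Maass newforms with $|t_g|\le Q^\kappa$, whose levels are distinct primes in $(Q,2Q]$. Let $1\le X\le Q$, $\sum_{n\le X}|b_n|^2\le1$ and $U\ge X^{1/4}Q^\epsilon$. If
\[
\Big|\sum_{n\le X}b_n\lambda_g(n)\Big|\ge U\qquad\text{for all }g\in\G,
\]
then
\[
|\G|\ll Q^\epsilon U^{-2j}\Big(X^j+Q^2\big(1+XU^{-2}+X^3U^{-8}\big)\Big).
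\]
\end{theorem}

Our reduction uses an amplifier in the sense of Iwaniec and Sarnak \cite{IS}, applied to $|f|$ rather than to $f$. Spreading mass by Hecke operators goes back to Bourgain and Lindenstrauss \cite{BL}. The closest published argument we know is Lewko's bound for the $\Lambda(4)$ constant of the squares \cite{Le}, which also majorizes a function pointwise by averages indexed by primes.

The large sieve for forms of varying level, via Rankin--Selberg $L$-functions, is due to Duke and Kowalski \cite{DK}. To prove Theorem \ref{large} we replace their convexity bound by the reflection method of Huxley and Jutila (see \cite{Ju}). This gives a recursion resembling Heath-Brown's for the quadratic large sieve \cite{HB}. We close the recursion by using the large polynomial itself as an amplifier.

\subsection{Sketch}
We ignore logarithms and cusps. Let $\Phi$ be $y^{k/2}|f|$, scaled to have mean square one. Let $\A$ be the average of the weight zero Hecke operators $T_\ell$ over the primes $\ell\asymp L$, where $L$ is a power of $\log q$. The triangle inequality gives $\Phi\ll\A\Phi$.

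Suppose that $\sum_{\ell\asymp L}\lambda_g(\ell)\ll L^\sigma$ for every Maass form $g$ of level $q$. On functions of mean zero, $\A$ then has norm at most $L^{\sigma-1}$ on $L^2$ and $L^{1/2}$ on $L^\infty$. So it is a contraction on $L^p$ for $p<6-4\sigma$, and the $L^p$-norm of $\Phi$ is $O(L^{1/2})$. The hypothesis does not involve $f$, so one exceptional set of levels serves all $f$. Theorem \ref{large} allows any $\sigma>3/4$ for almost all $q$.

For Theorem \ref{large}, let $\Delta(N)$ be the large sieve constant of $\G$ at length $N$. The $L$-function of $g\times g'$ has conductor $(qq')^2$ and root number $1$. Apart from a diagonal term, $\Delta(N)/\sqrt N$ is therefore invariant under $N\mapsto Q^4/N$. On the other hand, multiplying by the given polynomial shows that this ratio grows by a factor $U^2/\sqrt X>1$ when $N$ is replaced by $NX$. The two facts are compatible only if the diagonal dominates soon after $N=Q^2$.

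\section{Background}

From now on $Q$ is large, $q\in(Q,2Q]$ is prime, and $\ell$ denotes a prime. It suffices to count exceptional levels in such dyadic ranges.

\subsection{Functions on the modular curve}
Let $\mu$ be the hyperbolic probability measure on $\Gamma_0(q)\backslash\mathbb H$, with inner product $\langle\cdot,\cdot\rangle$ and norms $\|\cdot\|_{p,\mu}$. For $(n,q)=1$ the operators
\[
T_n\phi(z)=n^{-1/2}\sum_{ad=n}\ \sum_{b\bmod d}\phi\Big(\frac{az+b}{d}\Big)
\]
are self-adjoint and preserve nonnegativity. Fix a smooth, nonnegative, compactly supported point-pair invariant of mass one, and let $K$ be its integral operator. Then $K$ has the same two properties and commutes with the $T_n$. It acts on an eigenfunction with parameter $t$ by a scalar $h(t)$, where $|h(t)|\le1$ and $h(t)\ll_B(1+|t|)^{-B}$ for every $B$.

Put $W\phi(z)=\phi(-1/(qz))$ and
\[
E_1\phi(z)=\frac1{q+1}\sum_{\gamma\in\Gamma_0(q)\backslash SL_2(\mathbb Z)}\phi(\gamma z),\qquad E_2=WE_1W.
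\]
The $E_i$ are orthogonal projections. Let $V_i$ be the space of functions of mean zero in the image of $E_i$. We have an orthogonal decomposition
\begin{equation}\label{dec}
L^2(\mu)=\mathbb C\oplus V^{\rm old}\oplus V^{\rm new},\qquad V^{\rm old}=V_1+V_2,
\end{equation}
preserved by $T_n$, $K$ and $E_i$. At prime level all Eisenstein series come from level one, so $V^{\rm new}$ has an orthonormal basis of Maass newforms of level $q$.

We use the Kim--Sarnak bounds \cite{KS}, namely $|\lambda_g(n)|\le\tau(n)n^{7/64}$ and $|\Im t_g|\le 7/64$. On $V_1$, the operator $E_1W$ is $\sqrt q/(q+1)$ times the $q$th Hecke operator of level one. Hence
\[
\langle\phi_1,\phi_2\rangle\ll q^{-1/4}\|\phi_1\|_{2,\mu}\|\phi_2\|_{2,\mu}\qquad(\phi_i\in V_i).
\]
Let $R=(1-E_1)(1-E_2)$. It kills constants and is the identity on $V^{\rm new}$. For $\phi=\phi_1+\phi_2\in V^{\rm old}$ we have $R\phi=-(1-E_1)E_2\phi_1$ and $\|\phi\|_{2,\mu}^2=\sum_i\langle E_i\phi,\phi_i\rangle$. Therefore
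\begin{equation}\label{old}
\|R\phi\|_{2,\mu}\ll q^{-1/4}\|\phi\|_{2,\mu},\qquad
\|\phi\|_{2,\mu}\ll\|E_1\phi\|_{2,\mu}+\|E_2\phi\|_{2,\mu}.
\end{equation}

\subsection{$L$-functions}
A Maass newform $g$ of level $q$ satisfies $|\lambda_g(q)|=q^{-1/2}$,
\begin{equation}\label{hecke}
\lambda_g(m)\lambda_g(n)=\sum_{\substack{d\mid(m,n)\\ q\nmid d}}\lambda_g\Big(\frac{mn}{d^2}\Big),
\end{equation}
and Iwaniec's bound (see \cite[Section 19]{DFI})
\begin{equation}\label{rs}
\sum_{n\le x}\lambda_g(n)^2\ll_\epsilon x\,\big(q(1+|t_g|)\big)^\epsilon.
\end{equation}
The last bound also holds at level one.

Put $\lambda_g(n,d)=\lambda_g(n)$ if $q\nmid d$, and $\lambda_g(n,d)=0$ otherwise. Let $g,g'$ have the same parity and distinct prime levels $q,q'$. By Rankin--Selberg theory \cite{Ja},
\[
L(s,g\times g')=\sum_{n,d\ge1}\frac{\lambda_g(n,d)\lambda_{g'}(n,d)}{(nd^2)^s}
\]
is entire, has polynomial growth in vertical strips, and satisfies
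\begin{equation}\label{fe}
L(s,g\times g')=(qq')^{1-2s}\gamma(s;t_g,t_{g'})L(1-s,g\times g'),
\end{equation}
where, with $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$,
\[
\gamma(s;t,t')=\prod_{\pm,\pm}\frac{\Gamma_{\mathbb R}(1-s\pm it\pm it')}{\Gamma_{\mathbb R}(s\pm it\pm it')}.
\]
The root number is $1$ because the local constant at $q$ is the square of that of $g$, and similarly at $q'$. In the region $\Re s\le\frac12$, $|\Im t|,|\Im t'|\le\frac15$, the function $\gamma$ is holomorphic. For bounded $\Re s$ in that region, Stirling's formula gives
\begin{equation}\label{stir}
\gamma(s;t,t')\ll(1+|s|+|t|+|t'|)^{4-4\Re s}.
\end{equation}

For $f\in\B_k(q)$ we have $|\lambda_f(n)|\le\tau(n)$ by Deligne and Deligne--Serre. We also need a lower bound.

\begin{lemma}\label{amp}
For each $\epsilon>0$ there is $A_0=A_0(\epsilon)$ such that, for all but $O(Q^\epsilon)$ primes $q\in(Q,2Q]$, every $f\in\B_k(q)$ satisfies
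\begin{equation}\label{eff}
\sum_{L<\ell\le2L}|\lambda_f(\ell)|^2\gg\frac{L}{\log L}\qquad\text{for }(\log Q)^{A_0}\le L\le Q/2.
\end{equation}
\end{lemma}

\begin{proof}
By \cite{GJ}, $\Ad f$ is an isobaric sum of cuspidal representations $\Pi$ of $GL(n)$, $n\le3$. They have analytic conductor $O(Q^2)$, and $\sum_\Pi\lambda_\Pi(\ell)=|\lambda_f(\ell)|^2-1$ for $\ell\ne q$.

Each $\Pi$ is ramified at $q$ and at no other prime. Indeed, $\Ad f$ has conductor $q^2$, and if it is not cuspidal then each constituent has a nontrivial quadratic central character. Thus $\Pi$ determines $q$.

Thorner and Zaman \cite{TZ} proved that the cuspidal representations of $GL(n)$ of analytic conductor at most $C$ have in total $O((CT)^{c_n\eta})$ zeros with real part at least $1-\eta$ and height at most $T$. Take $\eta$ small in terms of $\epsilon$. Outside $O(Q^\epsilon)$ levels, none of our $L(s,\Pi)$ has such a zero with $T=Q$.

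Fix a nonzero smooth function $0\le w\le1$ supported in $(1,2)$. The explicit formula, with Deligne's bound for the prime powers, gives
\[
\sum_\ell(|\lambda_f(\ell)|^2-1)\,w(\ell/L)\log\ell\ll L^{1-\eta}\log Q.
\]
This is $o(L)$ if $A_0=2/\eta$, and the prime number theorem finishes the proof.
\end{proof}

We call $q$ \emph{regular} if \eqref{eff} holds for all $f\in\B_k(q)$.

\subsection{Cusp forms}
For $f\in\B_k(q)$, let $\Phi$ be the multiple of $y^{k/2}|f|$ with $\|\Phi\|_{2,\mu}=1$. Then
\begin{equation}\label{norm}
\|f\|_p\asymp q^{1/p-1/2}\|\Phi\|_{p,\mu}.
\end{equation}
Let $P$ be the number of primes in $(L,2L]$, and put
\[
\A_L=\frac1P\sum_{L<\ell\le2L}T_\ell K.
\]
This operator has norm $O(L^{1/2})$ on every $L^p(\mu)$.

\begin{lemma}\label{phi}
Let $q$ be regular and $(\log Q)^{A_0}\le L\le Q/2$. Then, pointwise,
\[
\Phi\ll\A_L\Phi,\qquad E_i(\Phi^2)\ll(\log q)^4\quad(i=1,2),\qquad \Phi^2\ll q(\log q)^4.
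\]
\end{lemma}

\begin{proof}
Taking absolute values in the Hecke relation for $f$ gives $|\lambda_f(\ell)|\Phi\le T_\ell\Phi$. In a disc model centred at any point, $\Phi$ is $(1-|\zeta|^2)^{k/2}$ times the modulus of a holomorphic function of $\zeta$. The sub-mean value property therefore gives $\Phi\ll K\Phi$. Finally $\sum_\ell|\lambda_f(\ell)|\gg P$, by \eqref{eff} and $|\lambda_f(\ell)|\le2$. This proves the first bound.

For the second, write
\[
\Phi(z)=c_f\Big|\sum_{n\ge1}\frac{\lambda_f(n)}{\sqrt n}(ny)^{k/2}e(nz)\Big|.
\]
The strip $0\le x<1$, $y>1/q$ covers each point of the curve $O(1)$ times \cite[Lemma 2.10]{Iw}. Integrating $\Phi^2$ over it gives $c_f^2\sum_{n\le q}|\lambda_f(n)|^2\ll q$. By \eqref{eff} with $L=Q/2$ we get $c_f^2\ll\log q$.

By \cite{AL} we have $W\Phi(z)=\Phi(-\bar z)$, which is the function attached to the conjugate newform. So it suffices to treat $E_1$, and we may assume $y\ge\sqrt3/2$. Now
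\[
(q+1)E_1(\Phi^2)(z)=\Phi(z)^2+\sum_{b\bmod q}(W\Phi)\Big(\frac{z+b}{q}\Big)^2.
\]
The first term is $O(c_f^2)$. In the sum, apply orthogonality modulo $q$ and then Cauchy--Schwarz in each residue class, using $\sum_{n\equiv r\ (q)}e^{-2\pi ny/q}\ll1$. This bounds the sum by a constant times
\[
qc_f^2\sum_{n\ge1}\frac{\tau(n)^2}{n}\Big(\frac{ny}{q}\Big)^ke^{-2\pi ny/q}\ll q(\log q)^4.
\]
The last bound of the lemma follows from $\Phi^2\le(q+1)E_1(\Phi^2)$.
\end{proof}

\section{Reduction of Theorem \ref{main}}

In this section and the next we assume Theorem \ref{large}. Choose $\eta>0$ small in terms of $\epsilon$, with $\eta<(3-p)/8$. Put
\[
\sigma=\frac{6-p}{4}-\eta,\qquad L=(\log Q)^{A_1},\qquad D(g)=\sum_{L<\ell\le2L}\lambda_g(\ell),
\]
where $A_1=\max(A_0(\epsilon),2/\eta)$. Call $q$ \emph{bad} if some Maass newform $g$ of level $q$ has $|t_g|\le L$ and $|D(g)|\ge L^\sigma$.

\subsection{Counting bad levels}
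Form $\G$ by choosing one such $g$ at each bad level. Let $j$ be a large fixed integer, and put $X=Q^{2/(j-1)}$ and $r=\lfloor\log X/\log 2L\rfloor$. By \eqref{hecke},
\[
D(g)^r=\sum_{n\le X}c_n\lambda_g(n)
\]
with coefficients independent of $g$.

As polynomials in the $\lambda(\ell)$, the $\lambda(n)$ are orthonormal for the product Sato--Tate measure. So $\sum c_n^2$ is the $2r$th moment of a sum of $P$ independent symmetric variables bounded by $2$. Khintchine's inequality gives $\sum c_n^2\le(8rL)^r$. Since $r\le\log Q\le L^{\eta/2}$, every $g\in\G$ satisfies
\[
\frac{|D(g)|^{2r}}{\sum c_n^2}\ge\Big(\frac{L^{2\sigma-1}}{8r}\Big)^r\ge(2L)^{(2\sigma-1-\eta)r}\ge X^{2\sigma-1-2\eta}=:U^2.
\]
The last exponent is $(4-p)/2-4\eta>1/2$, and $X^j=Q^2X$. Theorem \ref{large}, applied with a sufficiently small $\epsilon$, now gives
\[
|\G|\ll Q^{\eta}(X/U^2)^j=Q^{\eta+(p-2+8\eta)j/(j-1)}\ll Q^{p-2+\epsilon}.
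\]

\subsection{Contraction}
Let $q$ be regular and not bad, and consider $\A_LR$ on the three summands of \eqref{dec}. It kills constants. On $V^{\rm old}$ it has norm $O(L^{1/2}q^{-1/4})$, by \eqref{old}. On a newform $g$ it acts by
\[
D(g)h(t_g)/P\ll L^{\sigma-1}\log L.
\]
For $|t_g|\le L$ this holds because $q$ is not bad, and for $|t_g|>L$ it follows from the decay of $h$.

Thus $\A_LR$ has norm $O(L^{\sigma-1}\log L)$ on $L^2(\mu)$ and $O(L^{1/2})$ on $L^\infty(\mu)$. By the Riesz--Thorin theorem its norm on $L^p(\mu)$ is
\[
\ll L^{\frac2p(\sigma-1)+\frac12(1-\frac2p)}\log L=L^{-2\eta/p}\log L=o(1).
\]
By Cauchy--Schwarz and Lemma \ref{phi},
\[
(1-R)\Phi=E_1\Phi+E_2\Phi-E_1E_2\Phi\ll(\log q)^2
\]
pointwise. The first bound of that lemma therefore gives
\[
\|\Phi\|_{p,\mu}\ll\|\A_LR\Phi\|_{p,\mu}+\|\A_L(1-R)\Phi\|_{p,\mu}
\ll o(1)\|\Phi\|_{p,\mu}+L^{1/2}(\log q)^2.
\]
As $\Phi$ is bounded, the first term can be absorbed. In view of \eqref{norm}, Theorem \ref{main} follows with $A=A_1/2+2$. \qed

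\section{Reduction of Theorem \ref{four}}

Let $0<\eta<1/100$. Apply Theorem \ref{main} with $p=3-\eta$, and use the last bound of Lemma \ref{phi}. Outside $O(Q^{1-\eta/2})$ levels, $q$ is regular and
\begin{equation}\label{three}
\|\Phi\|_{3,\mu}^3\le\|\Phi\|_{\infty,\mu}^{\eta}\|\Phi\|_{p,\mu}^p\ll Q^\eta.
\end{equation}
This is the first assertion of Theorem \ref{four}.

Corollary \ref{triple} follows at once. If the root number is $-1$, the central value vanishes. Otherwise Watson's formula \cite[Theorem 3]{Wa}, the bound $L(1,\Ad f_i)\ll q^\epsilon$ and H\"older's inequality give
\[
L(\tfrac12,f_1\times f_2\times f_3)\ll q^{2+\epsilon}\Big|\int_{\Gamma_0(q)\backslash\mathbb H}y^{k_3}f_1f_2\overline{f_3}\,\frac{dx\,dy}{y^2}\Big|^2\le q^{2+\epsilon}\prod_i\|f_i\|_3^2.
\]

For the $L^4$-norm, \eqref{three} handles the values $\Phi\le Q^{2/15}$. Larger values need a long amplifier. For the rest of the paper, fix a smooth function $w\ge0$, supported in $[\frac12,5]$ and equal to $1$ on $[1,4]$. Let $\widetilde w$ be its Mellin transform.

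\subsection{Long sums}

\begin{lemma}\label{long}
For all but $O(Q^{1-\eta})$ primes $q\in(Q,2Q]$, every Maass newform $g$ of level $q$ satisfies
\[
h(t_g)^2\sum_{(n,q)=1}\lambda_g(n)w(n/X)\ll X^{1/2}Q^{2/15+3\eta}
\]
for all $Q^{8/15-2\eta}\le X\le Q^2$.
\end{lemma}

\begin{proof}
Take $\kappa\le\eta/4$ admissible in Theorem \ref{large} for $j=5$ and $\epsilon=\eta$. By the decay of $h$ we may assume $|t_g|\le Q^\kappa$. By \eqref{rs}, including the multiples of $q$ changes the sum by $O(Xq^{-3/2+\eta})=O(X^{1/2})$.

Apply Mellin inversion and the functional equation
\[
L(s,g)=\pm q^{1/2-s}\gamma_g(s)L(1-s,g).
\]
The gamma quotient $\gamma_g$ is holomorphic for $\Re s\le\frac12$ and has modulus one on $\Re s=\frac12$. Put $Y=Q^{7/15+3\eta}$. Then $XY\ge Q^{1+\eta}$, while $q(1+|t_g|)^2\ll Q^{1+\eta/2}$. Moving the contour far to the left shows that the dual terms with $n>Y$ contribute $O(1)$. For the other terms we return to $\Re s=\frac12$. The sum is thus $O(X^{1/2}(1+I_g))$, where
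\[
I_g=\int_{\mathbb R}|\widetilde w(\tfrac12+iv)|\,|P_g(v)|\,dv,\qquad P_g(v)=\sum_{n\le Y}\frac{\lambda_g(n)}{n^{1/2-iv}}.
\]
Note that $I_g$ does not depend on $X$.

Form $\G$ by choosing one $g$ with $I_g\ge Q^{2/15+3\eta}$ at each level where one exists. Put $U_0=Q^{2/15+2\eta}$. For $U\ge U_0$ we have $U\ge Y^{1/4}Q^\eta$ and
\[
Q^2(1+YU^{-2}+Y^3U^{-8})\ll Q^{7/3}\le Y^5.
\]
For each $v$, Theorem \ref{large} shows that $|P_g(v)|\ge U\log Q$ for at most
\[
O(Q^\eta Y^5U^{-10})=O\big(Q^{1-4\eta}(U_0/U)^{10}\big)
\]
forms $g\in\G$. Summing over dyadic $U$ gives
\[
\sum_{g\in\G}|P_g(v)|\ll U_0(\log Q)\big(|\G|+Q^{1-4\eta}\big).
\]
Integrating over $v$, we obtain $|\G|Q^\eta\ll(\log Q)(|\G|+Q^{1-4\eta})$. The lemma follows.
\end{proof}

\subsection{Level sets}
Let $q$ be a regular level for which \eqref{three} and Lemma \ref{long} hold. For $V\ge Q^{2/15}$ put $S=\{\Phi>V\}$ and $s=\mu(S)$. We claim that
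\begin{equation}\label{weak}
V^4s\ll Q^{2/15+5\eta}.
\end{equation}
By Lemma \ref{phi} we may assume $V^2\ll q(\log q)^4$. Put $L=V^2Q^{-\eta}$ and $X=L^2$. These lie in the ranges of Lemmas \ref{phi} and \ref{long}. We have
\[
Vs\le\langle\Phi,1_S\rangle\ll\langle\A_L\Phi,1_S\rangle\le\|\A_L1_S\|_{2,\mu}.
\]
Now $(\sum_\ell T_\ell)^2=P+\sum_{\ell,\ell'}T_{\ell\ell'}$, and every $\langle T_nK^21_S,1_S\rangle$ is nonnegative. We may therefore replace the products $\ell\ell'$ by all integers of that size:
\begin{equation}\label{maj}
P^2V^2s^2\ll Ps+\langle\mathcal T1_S,1_S\rangle,\qquad \mathcal T=\sum_{(n,q)=1}w(n/X)T_nK^2.
\end{equation}

Decompose $1_S$ according to \eqref{dec}. The constant component contributes $O(L^3s^2)$. By Lemma \ref{long}, the new component contributes $O(LQ^{2/15+3\eta}s)$.

On $V^{\rm old}$ the norm of $\mathcal T$ is $O(L^2\log Q)$. This follows from \eqref{rs} and the decay of $h$ for cusp forms of level one, and from the divisor bound for Eisenstein series. By \eqref{old} and Lemma \ref{phi}, the old component of $1_S$ has squared norm
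\[
\ll\sum_i\langle E_i1_S,1_S\rangle\le V^{-2}\sum_i\langle E_i(\Phi^2),1_S\rangle\ll sV^{-2}(\log Q)^4.
\]
Its contribution is thus $O(Ls)$. Since $P\asymp L/\log L$, \eqref{maj} becomes
\[
V^2s^2\ll(\log Q)^2\big(Ls^2+L^{-1}Q^{2/15+3\eta}s\big).
\]
The first term is $o(V^2s^2)$, and \eqref{weak} follows.

Summing \eqref{weak} over dyadic $V$ and using \eqref{three}, we obtain $\|\Phi\|_{4,\mu}^4\ll Q^{2/15+6\eta}$. By \eqref{norm} this proves Theorem \ref{four}. \qed

\section{Proof of Theorem \ref{large}}

Write $F\preccurlyeq G$ for $F\ll Q^{C\kappa}G$, where $C$ depends only on $j$. All lengths below are $O(Q^{j+4})$, so logarithms and divisor functions are $\preccurlyeq1$.

Splitting $\G$ into $O(Q^\kappa)$ classes, we may assume that its members have the same parity, and that $|t_g-t_0|\le\frac1{40}$, where $t_0$ is the parameter of one of them.

Let $\Delta(N)$ be the squared operator norm of the matrix $(\lambda_g(n))_{g\in\G,\,n\le N}$. It is nondecreasing in $N$, and $\Delta(1)=|\G|$. Put
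\[
\Theta(N)=\sup_{1\le M\le N}\frac{\Delta(M)}{M^{1/2}},\qquad Z=Q^{2+3\kappa},\qquad \rho=\frac{X^{1/2}}{U^2}\le Q^{-2\epsilon},
\]
with $\Theta(N)=0$ for $N<1$. We need two lemmas, proved in the next section.

\begin{lemma}\label{up}
For $1\le N\le Q^{j+3}$ we have $\Delta(N)\preccurlyeq U^{-2}\Delta(NX)$. Hence $\Theta(N)\preccurlyeq\rho\,\Theta(NX)$.
\end{lemma}

\begin{lemma}\label{down}
For $Z\le N\le Q^{j+4}$ we have
\[
\Delta(2N)-\Delta(N)\preccurlyeq N+N^{1/2}\Theta(Z^2/N).
\]
\end{lemma}

Sum Lemma \ref{down} over the lengths $2^iZ\le N$, and use $\Delta(Z)\le Z^{1/2}\Theta(Z)$. This gives
\begin{equation}\label{sum}
\Delta(N)\preccurlyeq N+\sup_{Z\le N'\le N}N'^{1/2}\,\Theta(Z^2/N')\qquad(Z\le N\le Q^{j+4}).
\end{equation}
In particular $\Theta(N)\preccurlyeq N^{1/2}+\Theta(Z)$ for all $N\le Q^{j+4}$. By Lemma \ref{up},
\begin{equation}\label{rec}
\Theta(M)\preccurlyeq\rho(MX)^{1/2}+\rho\,\Theta(Z)\qquad(M\le Z).
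\end{equation}
Take $M=Z$. For small $\kappa$ the last term can be absorbed, since $\rho\le Q^{-2\epsilon}$. Hence $\Theta(Z)\preccurlyeq\rho QX^{1/2}$, and \eqref{rec} becomes
\[
\Theta(M)\preccurlyeq\rho(MX)^{1/2}+\rho^2QX^{1/2}.
\]
Inserting this into \eqref{sum}, we find for $Z\le N\le Q^{j+4}$ that
\[
\Delta(N)\preccurlyeq N+\rho Q^2X^{1/2}+\rho^2Q(NX)^{1/2}\ll N+Q^2\big(XU^{-2}+X^3U^{-8}\big).
\]
Finally, $j$ applications of Lemma \ref{up} give $|\G|\preccurlyeq U^{-2j}\Delta(X^j)$. Taking $N=\max(X^j,Z)$, with $\kappa$ small in terms of $\epsilon$ and $j$, proves the theorem. \qed

\section{Proofs of Lemmas \ref{up} and \ref{down}}

\subsection{Amplification}
Let $(a_m)_{m\le N}$ be arbitrary. Every level exceeds $X$, so the condition $q\nmid d$ in \eqref{hecke} is automatic when $n\le X$. Thus
\[
\Big(\sum_{m\le N}a_m\lambda_g(m)\Big)\Big(\sum_{n\le X}b_n\lambda_g(n)\Big)=\sum_{n\le NX}c_n\lambda_g(n),\qquad c_n=\sum_{uv=n}\sum_da_{du}b_{dv},
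\]
with $c_n$ independent of $g$. By Cauchy--Schwarz,
\[
\sum_n|c_n|^2\le\max_{n\le NX}\tau(n)\sum_m\tau(m)|a_m|^2\sum_n\tau(n)|b_n|^2\preccurlyeq\sum_m|a_m|^2.
\]
It follows that
\[
U^2\sum_{g\in\G}\Big|\sum_{m\le N}a_m\lambda_g(m)\Big|^2\preccurlyeq\Delta(NX)\sum_m|a_m|^2,
\]
which is Lemma \ref{up}. \qed

\subsection{Functional equation}
We turn to Lemma \ref{down}. Put
\[
S(g,g')=\sum_{n,d\ge1}\lambda_g(n,d)\lambda_{g'}(n,d)\,w(nd^2/N).
\]
For any complex numbers $z_g$, keeping only the terms with $d=1$ shows that
\[
\sum_{N<n\le2N}\Big|\sum_gz_g\lambda_g(n)\Big|^2\le\sum_{g,g'}z_g\overline{z_{g'}}S(g,g').
\]
By duality it suffices to bound the right side when $\sum|z_g|^2=1$. The diagonal contributes $\preccurlyeq N$, by \eqref{rs}.

Let $g\ne g'$ have levels $q,q'$, and put $M=Z^2/N$. Write $S(g,g')$ as a Mellin integral, move the contour to $\Re s=-B$ with $B$ large, and apply \eqref{fe}. No poles are crossed. The $m$th coefficient of $L(s,g\times g')$ is $O(m)$. So by \eqref{stir} the dual terms with $nd^2>M$ contribute
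\[
\ll_BQ^{2+4\kappa}M^2\Big(\frac{Q^{4+4\kappa}}{NM}\Big)^B=Q^{2+4\kappa-2\kappa B}M^2\ll Q^{-10}.
\]
For the remaining terms move the contour to $\Re s=\frac12$. We obtain $S(g,g')=S^*(g,g')+O(Q^{-10})$, where
\[
S^*(g,g')=\frac1{2\pi i}\int_{(1/2)}\widetilde w(s)N^s(qq')^{1-2s}\gamma(s;t_g,t_{g'})\sum_{nd^2\le M}\frac{\lambda_g(n,d)\lambda_{g'}(n,d)}{(nd^2)^{1-s}}\,ds.
\]
The errors are harmless, since $|\G|\le Q$.

Define $S^*(g,g)$ by the same formula. By \eqref{rs} and \eqref{stir}, $S^*(g,g)\preccurlyeq(NM)^{1/2}=Z\le N$. It therefore remains to show that
\begin{equation}\label{last}
\sum_{g,g'\in\G}z_g\overline{z_{g'}}S^*(g,g')\preccurlyeq N^{1/2}\Theta(M),
\end{equation}
where the sum now runs over all pairs.

\subsection{Separation of variables}
On $\Re s=\frac12$, the factor $(qq')^{1-2s}$ is a product of two numbers of modulus one, depending on $g$ and on $g'$ respectively.

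The polydisc $|t-t_0|,|t'-t_0|\le\frac1{20}$ lies in the region of \eqref{stir}, because $\frac7{64}+\frac1{20}<\frac15$. By Cauchy's estimates,
\[
\gamma(s;t_g,t_{g'})=\sum_{a,b\ge0}c_{a,b}(s)\,u_g^a\,u_{g'}^b,\qquad c_{a,b}(s)\ll(Q^\kappa+|s|)^2,
\]
where $u_g=20(t_g-t_0)$ satisfies $|u_g|\le\frac12$. Insert this expansion and apply Cauchy--Schwarz in $n$ and $d$. Since $\widetilde w$ decays rapidly, the left side of \eqref{last} is
\[
\preccurlyeq N^{1/2}\sup_{|z'_g|\le|z_g|}\ \sum_{nd^2\le M}\frac1{d\sqrt n}\Big|\sum_gz'_g\lambda_g(n,d)\Big|^2.
\]
For fixed $d$, the condition $q\nmid d$ can be absorbed into $z'_g$. Each dyadic range of $n\le M$ then contributes $O(\Theta(M)/d)$. The supremum is therefore $O((\log Q)^2\Theta(M))$. This proves \eqref{last}, and with it Lemma \ref{down}. \qed

\end{document}
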